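\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Efficient Almost-Everywhere Transmission\\ with Optimal Fault Tolerance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a network of bounded degree, $t$ Byzantine nodes can isolate $\Omega(t)$ honest nodes. Upfal [PODC '92] showed that on a suitable network they can do no worse: all but $O(t)$ nodes can communicate reliably, even when $t$ is linear in the number of nodes $n$. His protocols, however, need exponential computation. Bafna and Minzer recently reduced the work to polylogarithmic, but their guarantee allows an $\varepsilon$ fraction of faults to cost a $\mathrm{poly}(\varepsilon)$ fraction of the nodes. We obtain both properties at once. For any constants $\gamma,\delta>0$ we give bounded-degree networks and deterministic protocols that lose at most $\delta t$ honest nodes, for every $t\le(1/2-\gamma)n$. A transmission takes $O(\log n)$ rounds and $(\log n)^{2+o(1)}$ work. The linear loss, the threshold $1/2$, and the number of rounds are all optimal. With one more logarithmic factor in the work, the guarantee holds even if the faulty nodes change in every round.
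\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a synchronous network on $n$ nodes, in which an unknown set of $t$ nodes is \emph{faulty} and may send arbitrary messages. Most protocols for Byzantine agreement and secure computation assume that any two honest nodes can exchange a bit reliably. This requires $G$ to have connectivity $\Omega(t)$~\cite{Dol82}, which rules out the sparse networks that can be built at scale. Dwork, Peleg, Pippenger, and Upfal~\cite{DPPU88} therefore introduced \emph{almost-everywhere} transmission. Here we design a network and a protocol for each pair of nodes. For each set of faults we may give up on a few honest nodes, called \emph{doomed}, but the protocol must work for every pair of the remaining honest nodes. Any protocol for the complete network can then be run on $G$, with the doomed nodes counted as faulty. This gives almost-everywhere agreement~\cite{DPPU88}, and it underlies almost-everywhere secure computation~\cite{GO08}.

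If the degree is bounded, then the adversary can doom $\Omega(t)$ nodes by corrupting their neighbors. Dwork et al.\ showed that the butterfly tolerates $t=O(n/\log n)$ faults with $O(t\log t)$ doomed nodes. The best possible form of guarantee was then obtained by Upfal.

\begin{theorem}[\cite{Upf94}]\label{thm:upfal}
There are a constant $\varepsilon>0$ and a family of bounded-degree networks with transmission protocols in which any $t\le\varepsilon n$ faults doom only $O(t)$ nodes.
\end{theorem}

The protocols in Theorem~\ref{thm:upfal} take exponential work. The goal in this area is $\mathrm{polylog}(n)$ work per transmission, summed over all nodes, since a sparse network is then nearly as efficient as a complete one. For a long time, efficient protocols for linearly many faults needed unbounded degree. Chandran, Garay, and Ostrovsky~\cite{CGO10} achieved polylogarithmic degree, and their construction was improved by Jayanti, Raghuraman, and Vyas~\cite{JRV20}. Bafna, Minzer, Vyas, and Yun~\cite{BMVY25} used high-dimensional expanders to route permutations in polylogarithmic degree under a constant fraction of \emph{edge} faults. Their routing scheme has since been refined and adapted to other settings~\cite{HR26,BNZ26,HSL26}.

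Bafna and Minzer~\cite{BM25} finally reached constant degree, by composing the networks of~\cite{BMVY25} with themselves and then with Upfal's. Their protocols take $\mathrm{polylog}(n)$ work and $\tilde O(\log n)$ rounds, and tolerate a small constant fraction of faults, which answered the main question of~\cite{DPPU88}. But the composition does not preserve the guarantee of Theorem~\ref{thm:upfal}. An $\varepsilon$ fraction of faults is only known to doom at most an $O(\varepsilon^c)$ fraction of the nodes, for a constant $c<1$, so the bound on the damage done by each fault grows without limit as faults become rarer. To our knowledge it has remained open whether Upfal's guarantee is compatible with polylogarithmic work.

\subsection{Our Results and Techniques}

We show that it is, and that the number of rounds and the fraction of faults can be made optimal at the same time.

\begin{theorem}\label{thm:main}
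Fix $\gamma\in(0,1/2)$ and $\delta\in(0,1]$. For every $n$ there are an $n$-node network of degree $O(1)$ and deterministic transmission protocols, each taking $O(\log n)$ rounds and $(\log n)^{2+o(1)}$ work, such that every set of $t\le(1/2-\gamma)n$ faulty nodes dooms at most $\delta t$ honest nodes. The network can be constructed in deterministic polynomial time. The protocols can be constructed by a randomized polynomial-time algorithm that succeeds with probability at least $1-1/n$.
\end{theorem}

The hidden constants depend only on $\gamma$ and $\delta$. They are very large, and we have not tried to reduce them. The protocols do not depend on $t$. In the edge-fault model of~\cite{BM25}, the theorem improves the doomed fraction from $\mathrm{poly}(\varepsilon)$ to $O(\varepsilon)$ (Corollary~\ref{cor:edges}). In Section~\ref{sec:limits} we check that the number of rounds, the linear dependence on $t$, and the threshold $1/2$ cannot be improved.

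Routing is easy when the fraction of faults is well below $1/\log n$, since a typical path of length $O(\log n)$ then meets no fault. Our main step is to show that a certain bounded-degree network can \emph{simulate itself with fewer faults}. Given a protocol, we produce another one on the same network, which works under a fault set $F$ provided that the original works under a much smaller set $F'$. This costs only $O(|F|)$ doomed nodes. We repeat the simulation until routing becomes easy. Because the successive fault sets shrink rapidly, the total number of doomed nodes is still $O(|F|)$. Hierarchies of this kind, built on von Neumann's majority voting~\cite{vN56}, are a classical defense against \emph{random} noise~\cite{Gac86,AB08}. Our task is to make one work against an adversary.

A natural attempt is to replace each node by a small bundle of nodes that samples the faults well, as is done with committees in~\cite{CGO10,JRV20} and with the links of a complex in~\cite{BMVY25}. In bounded degree, though, the members of a bundle are not adjacent. They have to vote over paths, and these paths must also sample the faults well. We arrange this using the left-right Cayley graph of a group, which was introduced for locally testable codes by Dinur, Evra, Livne, Lubotzky, and Mozes~\cite{DELLM22} (see also~\cite{PK22}). A node $x$ is represented either by a \emph{row} of nodes $xb$ or by a \emph{column} of nodes $cx$, where $b$ and $c$ are random words in the generators. A row talks to a column along the paths $xb\to cxb\to cx$. Each node on the first half of such a path is randomized by all of $b$, and each node on the second half by all of $c$. So ordinary expansion suffices, and we need neither the complexes of~\cite{BMVY25} nor Theorem~\ref{thm:upfal}.

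This gives a random protocol that works with good probability for each pair outside a small set. To finish, we take the majority of $O(\log n)$ samples per pair and fix them once and for all. (The protocols of~\cite{BM25} are also fixed by random choices.) Some pairs may still fail. But we show that no attack makes many \emph{disjoint} pairs fail, so we can afford to doom the endpoints of a maximal family of disjoint failing pairs.

\subsubsection*{Mobile Faults}
Our protocols never try to identify the faulty nodes, and they keep no state other than the last round of messages. So they also withstand an adversary that moves, and that may corrupt every node at some point of a single transmission.

\begin{theorem}\label{thm:mobile}
Theorem~\ref{thm:main} remains true, with work $(\log n)^{3+o(1)}$, if the adversary may corrupt a different set of at most $t$ nodes in each round.
\end{theorem}

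\section{Notation and Preliminaries}

Logarithms are to base $2$. In each round every node may send a message to each neighbor and to itself. A \emph{scheme} consists of a deterministic protocol for each ordered pair $(u,v)$ of distinct nodes, in which $u$ is given a bit and $v$ outputs a bit. As in~\cite{BM25}, the protocols are fixed in advance, and the \emph{work} of a protocol is the total size of the Boolean circuits evaluated by the nodes. We also count every bit sent.

Our protocols only forward bits and take majorities, following a fixed timetable. A majority of $q$ bits costs $O(q)$ work. Missing bits are read as $0$, and ties are resolved to $0$. After the first round, the messages that a node sends depend only on those it received in the previous round. In particular, its memory is just the message it sends to itself.

\begin{definition}
A \emph{$t$-attack} is a sequence $T=(T_1,T_2,\dots)$ of sets of at most $t$ nodes, one for each round. In round $i$, all messages sent by nodes of $T_i$ are arbitrary. The attack is \emph{static} if all the $T_i$ are equal. It \emph{dooms at most $x$ nodes} if there is a set $D$ with $|D|\le x$ such that, for all distinct $u,v\notin T_1\cup D$, the protocol for $(u,v)$ makes $v$ output the bit of $u$, whatever this bit and the corrupted messages are.
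\end{definition}

Theorem~\ref{thm:main} concerns static attacks and Theorem~\ref{thm:mobile} concerns all attacks. The two proofs differ only in a final union bound, so we let faults depend on time throughout.

Let $\Gamma$ be a group of order $N$, and let $S$ be a symmetric multiset of its elements. We call the elements of $\Gamma$ \emph{sites}. For $g:\Gamma\to\mathbb R$, define $Lg(x)=\mathbb E_{a\in S}\,g(ax)$ and $Rg(x)=\mathbb E_{a\in S}\,g(xa)$. The Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$ with respect to $\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\pm1&1\end{smallmatrix}\right)$ are expanders. Taking a constant power of the lazy random walk puts this fact in the following form.

\begin{theorem}[{see \cite[Section 4.4]{Lub94}}]\label{thm:group}
For every prime $p$, the group $\Gamma=\mathrm{SL}_2(\mathbb F_p)$, of order $p(p^2-1)$, has an explicit symmetric multiset $S$ of size $O(1)$ such that $\|Lg\|_2\le\frac12\|g\|_2$ whenever $\sum_x g(x)=0$.
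\end{theorem}

We fix such $\Gamma$ and $S$. The same bound holds for $R$, which is conjugate to $L$ by the map $x\mapsto x^{-1}$.

\begin{lemma}\label{lem:sample}
Let $X\subseteq\Gamma$, let $i,j\ge0$, and let $\eta>0$. At most $4^{-(i+j)}|X|/\eta^2$ sites $x$ satisfy $L^iR^j\mathbf 1_X(x)\ge|X|/N+\eta$.
\end{lemma}
\begin{proof}
The function $g=\mathbf 1_X-|X|/N$ has sum zero, and $\|g\|_2^2\le|X|$. Both operators fix constants and preserve sums. Hence $\|L^iR^jg\|_2^2\le4^{-(i+j)}|X|$, and each site in question contributes at least $\eta^2$ to the left side.
\end{proof}

We will also use the bounded differences inequality~\cite{McD89}: if $Z$ is a function of $q$ independent variables, and changing one variable changes $Z$ by at most $\lambda$, then $\Pr[Z\ge\mathbb EZ+\eta]\le\exp(-2\eta^2/(q\lambda^2))$.

A \emph{left walk} of length $\ell$ is a sequence of sites $P=(x_0,\dots,x_\ell)$ with $x_{i+1}\in Sx_i$ for all $i$. A \emph{right walk} has $x_{i+1}\in x_iS$ instead. Reversal preserves both kinds of walk. If $P$ is a left walk then so is $Pb=(x_0b,\dots,x_\ell b)$ for any $b\in\Gamma$, and if $P$ is a right walk then so is $cP$ for any $c\in\Gamma$. For a word $w\in S^r$, we write $w^{(i)}$ for the product of its first $i$ letters, $w_{(i)}$ for the product of its last $i$ letters, and $w$ also for the whole product. Thus $(xw^{(i)})_{i=0}^r$ is a right walk from $x$ to $xw$, and $(w_{(i)}x)_{i=0}^r$ is a left walk from $x$ to $wx$.

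\section{Cayley Networks}\label{sec:cayley}

We begin with the case in which the nodes are the sites, the fraction of faults is a small constant, and the protocol may be random. It is convenient to describe protocols as layered circuits of majority gates.

\begin{definition}
A \emph{schedule} is a sequence of $h\ge1$ \emph{stages}, where stage $j$ has an integer length $\ell_j\ge1$ and a side (left or right). Its \emph{duration} is $\Lambda=\sum_j\ell_j$. A \emph{circuit} from $u$ to $v$ with this schedule has layers of gates numbered $0,\dots,h$, and each gate is placed at a site. Layer $0$ is a single input gate at $u$, and layer $h$ is a single output gate at $v$. Each gate in layer $j\ge1$ has one or more incoming \emph{wires} from layer $j-1$. Each such wire is a walk from the site of its tail to the site of its head, with the length and side of stage $j$, and it starts at time $\ell_1+\dots+\ell_{j-1}$. The \emph{width} is the largest number of wires in a stage.
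\end{definition}

\begin{definition}
A \emph{fault pattern} is a sequence $F=(F_0,F_1,\dots)$ of sets of sites, and $\|F\|=\max_\tau|F_\tau|$. A walk $(x_0,\dots,x_\ell)$ starting at time $\tau$ \emph{meets} $F$ if $x_i\in F_{\tau+i}$ for some $i$, and otherwise \emph{avoids} $F$. For $\alpha\in(0,1]$ we define \emph{$(F,\alpha)$-soundness} inductively. The input gate is sound. A wire is sound if its tail is sound and it avoids $F$. Any other gate is sound if at least an $\alpha$ fraction of its incoming wires are sound. The circuit is sound if its output gate is.
\end{definition}

When $\alpha>1/2$, every sound gate computes the input bit. So our aim is a circuit of small duration and width that is likely to be sound.

\subsection{Fault Reduction}

Fix an integer $r\ge128$. For a site $x$ and words $b,c\in S^r$, the \emph{corner} at $x$ is the walk
\[
\kappa(x,b,c)=\bigl(xb,\ c_{(1)}xb,\ \dots,\ cxb,\ cxb^{(r-1)},\ \dots,\ cxb^{(1)},\ cx\bigr),
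\]
which takes $r$ left steps and then $r$ right steps. For a left or right walk $P=(x_0,\dots,x_\ell)$, let
\[
\mathrm{route}(P,b,c)=\begin{cases}Pb\text{ followed by }\kappa(x_\ell,b,c)&\text{if $P$ is a left walk,}\\ \kappa(x_0,b,c)\text{ followed by }cP&\text{if $P$ is a right walk.}\end{cases}
\]
(For a wire, the case is determined by the side of its stage.) The route goes from $x_0b$ to $cx_\ell$, has length $\ell+2r$, and consists of a left walk followed by a right walk. Algorithm~\ref{alg:expand} replaces each gate by $s$ copies, and joins the copies by routes.

\begin{algorithm}[ht]
\caption{$\textsc{Expand}(C,r,s)$, for a circuit $C$ from $u$ to $v$ whose stages have length at least $2$}
\label{alg:expand}
\begin{algorithmic}[1]
\STATE Split each stage of length $\ell$ into $2\lceil\ell/(2r^5)\rceil$ stages whose lengths differ by at most one, longer ones first, by inserting gates with one incoming wire. Call the result $\bar C$.
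\STATE For each gate in an even layer of $\bar C$, at site $x$, choose $s$ words $b\in S^r$ and place a copy at $xb$ for each. In odd layers, choose $s$ words $c\in S^r$ and place the copies at $cx$. All words are uniform and independent.
\STATE For each wire $P$ of $\bar C$, join every copy of its tail to every copy of its head. If the two copies have words $b$ (even layer) and $c$ (odd layer), use $\mathrm{route}(P,b,c)$ when the tail is even, and the reverse of $\mathrm{route}(P^{\mathrm{rev}},b,c)$ when the tail is odd.
\STATE Turn each route into two wires by inserting a gate where it changes side.
\STATE Add an input gate at $u$, and join it to each copy $ub$ of the old input by the walk $(ub^{(i)})_{i=0}^r$.
\STATE Add an output gate at $v$, and join each copy $vb$ of the old output to it by the reverse of $(vb^{(i)})_{i=0}^r$.
\RETURN the circuit built in steps 2--6
\end{algorithmic}
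\end{algorithm}

The stages of $\bar C$ have lengths between $1$ and $r^5$. Their number is even, so the old output is in an even layer, as step 6 requires. We first prove that the new circuit withstands many more faults than the old one.

\begin{lemma}\label{lem:reduce}
Let $\sigma$ be a schedule of duration $\Lambda$ whose stages have length at least $2$, and let $\|F\|\le2^{-r}N$. There are a fault pattern $F'$ and a set $D\subseteq\Gamma$, depending only on $r$, $\sigma$, and $F$, with
\[
\|F'\|\le2^{-r}\|F\|\qquad\text{and}\qquad|D|\le5r^2\|F\|,
\]
such that the following holds. Let $u,v\notin D$ and $\alpha\in(2/r,1]$, and let $C$ be an $(F',\alpha)$-sound circuit from $u$ to $v$ with schedule $\sigma$ and width $W$. Then $\textsc{Expand}(C,r,s)$ is $(F,\alpha-2/r)$-sound with probability at least $1-(W\Lambda+2)e^{-s/(4r^4)}$.
\end{lemma}
\begin{proof}
We start by defining $F'$. Let $0=\tau_0<\tau_1<\dots<\tau_p=\Lambda$ be the times of the layers of $\bar C$, which depend only on $\sigma$ and $r$. In the new circuit, the copies of layer $j$ are reached at time $\tau_j+(2j+1)r$. Consider a route that replaces a wire $P$ in stage $j$ of $\bar C$. By the definition of routes,
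\begin{itemize}
\item[$(*)$] each site of the route has the form $c_{(i)}xb$ or $cxb^{(i)}$, where $0\le i\le r$ and $x$ is the site of $P$ at some time $\tau\in[\tau_{j-1},\tau_j]$, and the route visits it at a time in $[\tau+(2j-1)r,\ \tau+(2j+1)r]$.
\end{itemize}
Here the form, the index $i$, and both times depend only on the position along the route, and not on $b$ or $c$.

For $0\le\tau\le\Lambda$, let $I(\tau)$ be the union of the integer intervals $[\tau+(2j-1)r,\tau+(2j+1)r]$ over all $j$ with $\tau\in[\tau_{j-1},\tau_j]$. There are at most two such $j$, so $|I(\tau)|\le5r$. Put $X_\tau=\bigcup_{\tau'\in I(\tau)}F_{\tau'}$ and $\theta=1/(4r^7)$, and define
\[
F'_\tau=\bigl\{x:\ L^iR^r\mathbf 1_{X_\tau}(x)>\theta\ \text{ or }\ L^rR^i\mathbf 1_{X_\tau}(x)>\theta\ \text{ for some }0\le i\le r\bigr\}.
\]
For $\tau>\Lambda$ let $F'_\tau=\emptyset$. Since $r\ge128$, we have $1280r^{16}\le2^r$. In particular $|X_\tau|/N\le5r2^{-r}\le\theta/2$. So we may apply Lemma~\ref{lem:sample} with $\eta=\theta/2$ to each of the at most $4r$ operators above, which gives
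\[
|F'_\tau|\le4r\cdot4^{-r}\cdot5r\|F\|\cdot64r^{14}=1280r^{16}\,4^{-r}\|F\|\le2^{-r}\|F\|.
\]

Next we define $D$. Put a site $x$ in $D$ if, for uniform $b\in S^r$, the walk $(xb^{(i)})_{i=0}^r$ started at time $0$ meets $F$ with probability more than $1/(2r)$. Also put $x$ in $D$ if this holds for the reversed walk started at time $\Lambda+(2p+1)r$. For fixed $b$ and $i$, the map $x\mapsto xb^{(i)}$ is a bijection. Thus in each of the two cases the probabilities sum, over all $x$, to at most $(r+1)\|F\|$. Hence $|D|\le4r(r+1)\|F\|\le5r^2\|F\|$.

Now let $C$ be as in the statement. We claim that the following two properties hold with the stated probability.
\begin{enumerate}
\item[(a)] For every wire of $\bar C$ that avoids $F'$, at most $s^2/r^2$ of its $s^2$ routes meet $F$.
\item[(b)] In each of steps 5 and 6, at most $s/r$ of the $s$ walks meet $F$.
\end{enumerate}
For independent uniform words $b,c$ and any set $X$ we have
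\[
\Pr[c_{(i)}xb\in X]=L^iR^r\mathbf 1_X(x)\qquad\text{and}\qquad\Pr[cxb^{(i)}\in X]=L^rR^i\mathbf 1_X(x).
\]
Suppose that a wire of $\bar C$ avoids $F'$. By $(*)$ and the definition of $F'$, each position on one of its routes is faulty, at the time it is visited, with probability at most $\theta$. A route has at most $r^5+2r+1\le2r^5$ positions, so it meets $F$ with probability at most $1/(2r^2)$. The fraction of the $s^2$ routes that meet $F$ is a function of $2s$ independent words, each of which affects it by at most $1/s$. So this fraction exceeds $1/r^2$ with probability at most $e^{-s/(4r^4)}$. Similarly, since $u,v\notin D$, each half of (b) fails with probability at most $e^{-s/(2r^2)}\le e^{-s/(4r^4)}$. As $\bar C$ has at most $W\Lambda$ wires, the claim follows by a union bound.

It remains to deduce soundness from (a) and (b). Subdividing a sound wire produces sound wires and gates, so $\bar C$ is $(F',\alpha)$-sound. Call a gate of the new circuit \emph{good} if it is $(F,\alpha-2/r)$-sound. We show by induction on the layer that every sound gate of $\bar C$ has at least $(1-1/r)s$ good copies. For the input gate, this follows from (b).

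Consider any other sound gate, with $q$ incoming wires. At least $\alpha q$ of them are sound, and by (a) at most $qs^2/r^2$ routes of these sound wires meet $F$. So all but at most $s/r$ copies of the gate receive at most $qs/r$ of the routes that meet $F$ and belong to sound wires. Take such a copy. It has $qs$ incoming routes, of which at least $\alpha qs$ belong to sound wires. Among the latter, at most $qs/r$ meet $F$, and by induction at most $qs/r$ start at a copy that is not good. This leaves at least $(\alpha-2/r)qs$ routes that start at a good copy and avoid $F$. Both wires of each such route are sound, so the copy is good. This completes the induction.

In particular, the old output has at least $(1-1/r)s$ good copies. By (b), at least a $1-2/r\ge\alpha-2/r$ fraction of the wires into the new output are sound.
\end{proof}

We will apply \textsc{Expand} a growing number of times, so we cannot afford to multiply the duration by a constant each time. The next lemma shows that we do not. The reason is that on a long wire, a corner costs $2r$ steps but is needed only about once in $r^5$ steps.

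\begin{lemma}\label{lem:cost}
Let $C$ have $h$ stages, duration $\Lambda$, and width $W$. Then $\textsc{Expand}(C,r,s)$ has width at most $s^2W$. Its schedule depends only on $r$ and the schedule of $C$, and all its stages have length at least $r$. Its duration $\Lambda'$ and number of stages $h'$ satisfy
\[
\Lambda'+r^4h'\le(1+4/r)\bigl(\Lambda+(2r)^4h\bigr).
\]
\end{lemma}
\begin{proof}
Each wire of $\bar C$ becomes $s^2$ routes. All routes from one stage of $\bar C$ start on the same side and change side after the same number of steps, and both of their parts have length at least $r$. This proves everything but the inequality. The circuit $\bar C$ has $p\le\Lambda/r^5+2h$ stages, and we have $h'=2(p+1)$ and $\Lambda'=\Lambda+2r(p+1)$. Therefore
\[
\Lambda'+r^4h'\le\Lambda+4r^4(p+1)\le\Lambda+4r^4(\Lambda/r^5+3h)=(1+4/r)\Lambda+12r^4h.\qedhere
\]
\end{proof}

\subsection{Repeated Reduction}

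We start from a single walk through a random intermediate site, as in Valiant--Brebner routing~\cite{VB81}. Let $\Delta=\lfloor\log N\rfloor+1$. By Theorem~\ref{thm:group}, every entry of the matrix $L^\Delta$ is at least $1/N-2^{-\Delta}>0$. So for every $g\in\Gamma$ we can fix a word $\omega(g)\in S^\Delta$ with product $g$, and such words can be found in polynomial time by dynamic programming. Let $Q(u,w)$ be the left walk $\bigl(\omega(wu^{-1})_{(i)}\,u\bigr)_{i=0}^\Delta$ from $u$ to $w$.

Set $r_k=128\cdot2^k$, and note that $\sum_k1/r_k=1/64$. Let $K$ be the least integer with $r_K\ge128+\log(200(\Delta+1))$, and let $s=r_K^6$. Then $r_K=\Theta(\log\log N)$ and $K=O(\log\log\log N)$.

\begin{algorithm}[ht]
\caption{Random circuit from $u$ to $v$}
\label{alg:circuit}
\begin{algorithmic}
\STATE Choose $w\in\Gamma$ uniformly at random
\STATE $C_K\leftarrow$ the circuit whose only wire is $Q(u,w)$ followed by the reverse of $Q(v,w)$
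\FOR{$k=K-1$ down to $0$}
\STATE $C_k\leftarrow\textsc{Expand}(C_{k+1},r_k,s)$
\ENDFOR
\RETURN $C_0$
\end{algorithmic}
\end{algorithm}

By Lemma~\ref{lem:cost}, the schedule $\sigma_k$ of $C_k$ is the same for all $u,v$ and all random choices.

\begin{theorem}\label{thm:size}
Every $C_k$ has duration $O(\log N)$ and width $(\log N)^{o(1)}$.
\end{theorem}
\begin{proof}
The width is at most $s^{2K}=2^{O((\log\log\log N)^2)}$. Let $\sigma_k$ have $h_k$ stages and duration $\Lambda_k$, and put $\Phi_k=\Lambda_k+r_k^4h_k$. Since $r_{k+1}=2r_k$, Lemma~\ref{lem:cost} gives $\Phi_k\le(1+4/r_k)\Phi_{k+1}$. Hence $\Lambda_k\le e^{1/16}\Phi_K=e^{1/16}(2\Delta+r_K^4)=O(\log N)$.
\end{proof}

\begin{theorem}\label{thm:sound}
Let $N$ be sufficiently large, and let $\|F\|\le2^{-128}N$. There is a set $D\subseteq\Gamma$ with $|D|\le2^{18}\|F\|$ such that, for all $u,v\notin D$, Algorithm~\ref{alg:circuit} returns an $(F,31/32)$-sound circuit with probability at least $15/16$.
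\end{theorem}
\begin{proof}
Let $F^0=F$. For $k=0,\dots,K-1$, let $F^{k+1}$ and $D_k$ be the pattern and the set that Lemma~\ref{lem:reduce} provides for $r_k$, $\sigma_{k+1}$, and $F^k$. By induction,
\[
\|F^k\|\le2^{128-r_k}\|F\|\le2^{-r_k}N,
\]
so the lemma applies at every step. Moreover,
\[
\sum_{k<K}|D_k|\le\sum_{k\ge0}5r_k^2\,2^{128-r_k}\|F\|\le10\cdot128^2\,\|F\|,
\]
because each term of the series is at most half of the previous one.

Let $D_K$ consist of the sites $x$ for which $Q(x,w)$ started at time $0$, or its reverse started at time $\Delta$, meets $F^K$ with probability more than $1/100$ over $w$. For each $x$ the element $g=wx^{-1}$ is uniform, and for fixed $g$ and $i$ the map $x\mapsto\omega(g)_{(i)}x$ is a bijection. So in each of the two cases the probabilities sum to at most $(\Delta+1)\|F^K\|$. By the choice of $K$, we get $|D_K|\le200(\Delta+1)\|F^K\|\le\|F\|$. Thus $D=D_0\cup\dots\cup D_K$ has the claimed size.

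Let $u,v\notin D$, and put $\alpha_k=1-\sum_{j=k}^{K-1}2/r_j\ge31/32$. With probability at least $49/50$ the wire of $C_K$ avoids $F^K$, and then $C_K$ is $(F^K,\alpha_K)$-sound. Now condition on any $(F^{k+1},\alpha_{k+1})$-sound value of $C_{k+1}$. By Lemma~\ref{lem:reduce} and Theorem~\ref{thm:size}, the circuit $C_k$ fails to be $(F^k,\alpha_k)$-sound with probability at most
\[
(\log N)^{1+o(1)}e^{-s/(4r_k^4)}\le(\log N)^{1+o(1)}e^{-r_K^2/4}=(\log N)^{-\omega(1)}.
\]
The total failure probability is therefore at most $1/50+o(1)\le1/16$.
\end{proof}

\section{General Networks}\label{sec:general}

Three things separate Theorem~\ref{thm:sound} from Theorem~\ref{thm:main}: the number of nodes is the order of a group, the constants are poor, and the protocol is random. We handle the first two by letting a constant-size committee play each site, a standard device going back to Bracha~\cite{Bra87}. We then remove the randomness. We may assume that $n$ is large, since otherwise the complete graph has bounded degree.

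\subsection{Committees}

By Bertrand's postulate, we can choose the group in Theorem~\ref{thm:group} with $n/\gamma\le N=O(n/\gamma)$. Let $V$ be the set of $n$ nodes. Fix a surjection $\varphi:\Gamma\to V$ whose fibers have size at most $\lceil N/n\rceil\le(1+\gamma)N/n$, and an injection $\psi:V\to\Gamma$. Let $\rho$ be a constant to be chosen below. Each site $x$ has one \emph{seat} for every word $b\in S^\rho$, and this seat is hosted by the node $\varphi(xb)$.

The network joins the host of each seat of $x$ to the host of each seat of $y$, whenever $y\in Sx\cup xS$. It also joins each node $u$ to the hosts of the seats of $\psi(u)$. A node hosts at most $\lceil N/n\rceil|S|^\rho$ seats, so the degree is bounded.

A circuit from $\psi(u)$ to $\psi(v)$ of duration $\Lambda$ is run in $\Lambda+2$ rounds, as follows. In round $1$, node $u$ sends its bit to all seats of $\psi(u)$, which take it as the value of the input gate. Suppose that a wire is at $x$ at time $\tau$ and at $y$ at time $\tau+1$. Then in round $\tau+2$ every seat of $x$ sends its value for this wire to every seat of $y$, and each seat of $y$ adopts the majority. At a gate, each seat takes the majority of its values for the incoming wires, and uses the result for all outgoing wires. In round $\Lambda+2$, the seats of $\psi(v)$ send their values for the output gate to $v$, which takes the majority.

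For an attack $T$, define the pattern $F(T)$ as follows: for $0\le\tau\le\Lambda$, a site is in $F(T)_\tau$ if at least half of its seats are hosted by nodes of $T_{\tau+2}$. Later sets of the pattern are empty.

\begin{lemma}\label{lem:run}
If $u\notin T_1$ and the circuit is $(F(T),31/32)$-sound, then under the attack $T$ node $v$ obtains the bit of $u$.
\end{lemma}
\begin{proof}
Let $\beta$ be the bit. We show by induction that every seat at a sound gate computes $\beta$ from the messages it receives. This holds at the input gate because $u\notin T_1$. At each step of a sound wire, more than half of the sending seats are uncorrupted in that round. So if they all hold $\beta$, then every receiving seat adopts $\beta$. At a sound gate more than half of the incoming wires are sound, so every seat computes $\beta$. Finally, the output gate has a sound incoming wire. Hence $\psi(v)\notin F(T)_\Lambda$, and $v$ obtains $\beta$.
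\end{proof}

\begin{lemma}\label{lem:committees}
There is a constant $\rho=\rho(\gamma,\delta)$ such that every $t$-attack $T$ with $t\le(1/2-\gamma)n$ satisfies $\|F(T)\|\le2^{-128}\delta t$.
\end{lemma}
\begin{proof}
Let $X=\varphi^{-1}(T_{\tau+2})$. Then $|X|\le(1+\gamma)tN/n\le(1/2-\gamma/2)N$. A site $x$ lies in $F(T)_\tau$ exactly when $R^\rho\mathbf 1_X(x)\ge1/2$. By Lemma~\ref{lem:sample} with $\eta=\gamma/2$, the number of such sites is at most $4^{1-\rho}|X|/\gamma^2=O(4^{-\rho}t/\gamma^3)$. So any sufficiently large $\rho$ will do.
\end{proof}

\subsection{Deterministic Protocols}

For each ordered pair $(u,v)$, we sample $m$ circuits from $\psi(u)$ to $\psi(v)$ using Algorithm~\ref{alg:circuit}, with all samples independent. The protocol for $(u,v)$ runs these circuits in parallel, and $v$ outputs the majority of the $m$ results. Once sampled, the protocol is deterministic. By Theorem~\ref{thm:size} it takes $\Lambda+2=O(\log n)$ rounds and $m(\log n)^{1+o(1)}$ work, since each step of each wire costs $O(1)$.

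One would like to show that every pair outside the set of Theorem~\ref{thm:sound} succeeds under every attack. This is too much to ask, since an adversary who knows the samples can corrupt the few nodes that relay the messages of any one pair. What we can show is that the adversary cannot do this to many disjoint pairs at once.

\begin{theorem}\label{thm:fix}
Let $A\ge1$, and for each integer $0\le t\le(1/2-\gamma)n$ let $\mathcal T_t$ be a family of at most $n^{At}$ $t$-attacks. Let $m=\lceil(4A/\delta+4)\log n\rceil$. With probability at least $1-1/n$, for every $t$, every attack in $\mathcal T_t$ dooms at most $\delta t$ nodes.
\end{theorem}
\begin{proof}
Fix $t$ and $T\in\mathcal T_t$. By Lemma~\ref{lem:committees}, Theorem~\ref{thm:sound} applies to $F(T)$. Let $B(T)\subseteq V$ be the preimage under $\psi$ of the set it provides. This set does not depend on the samples, and $|B(T)|\le2^{18}\cdot2^{-128}\delta t\le\delta t/2$.

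Call an ordered pair of distinct nodes outside $B(T)$ \emph{bad for $T$} if at least half of its circuits are not $(F(T),31/32)$-sound. A given pair is bad with probability at most $2^m(1/16)^{m/2}=2^{-m}$, and these events are independent for different pairs. Let $q=\lfloor\delta t/4\rfloor+1$, so that $t\le4q/\delta$. The probability that some attack in $\mathcal T_t$ has $q$ node-disjoint bad pairs is at most
\[
n^{At}\cdot n^{2q}\cdot2^{-mq}\le\bigl(n^{4A/\delta+2}\,2^{-m}\bigr)^q\le n^{-2}.
\]
So with probability at least $1-1/n$ this happens for no $t$.

Assume this, and let $T\in\mathcal T_t$. Choose a maximal family of node-disjoint bad pairs for $T$. It has at most $q-1\le\delta t/4$ members, and by maximality every bad pair shares a node with one of them. Let $D$ consist of $B(T)$ and the nodes of these pairs, so that $|D|\le\delta t$. If $u,v\notin T_1\cup D$ are distinct, then more than half of their circuits are sound. By Lemma~\ref{lem:run}, node $v$ outputs the bit of $u$.
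\end{proof}

There are at most $n^t$ static attacks with exactly $t$ faulty nodes, so for these we may take $A=1$ and $m=O(\log n)$. The network and the samples can be computed in polynomial time. This proves Theorem~\ref{thm:main}.

\section{Extensions and Limits}

\subsection{Mobile Faults and Edge Faults}

Only the number of attacks changes when the faults are allowed to move.

\begin{proof}[Proof of Theorem~\ref{thm:mobile}]
The protocols last $\Lambda+2=O(\log n)$ rounds, regardless of $m$. There are at most $(n+1)^t\le n^{2t}$ sets of at most $t$ nodes, and hence at most $n^{2(\Lambda+2)t}$ $t$-attacks. Apply Theorem~\ref{thm:fix} with $A=2(\Lambda+2)$, which gives $m=O(\log^2n)$.
\end{proof}

In the edge-fault model~\cite{CGO12,BM25}, the adversary instead controls all messages on a fixed set of edges, and every node that is given up counts as doomed.

\begin{corollary}\label{cor:edges}
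There are bounded-degree networks with schemes taking $O(\log n)$ rounds and $(\log n)^{2+o(1)}$ work in which, for every $\varepsilon\ge0$, corrupting an $\varepsilon$ fraction of the edges dooms an $O(\varepsilon)$ fraction of the nodes.
\end{corollary}
\begin{proof}
Use Theorem~\ref{thm:main} with $\gamma=1/4$ and $\delta=1$, and regard both endpoints of each corrupted edge as faulty. This gives $t=O(\varepsilon n)$ faulty nodes. If $t\le n/4$, we give up at most $2t$ nodes in all. Otherwise we can afford to give up all $n<4t$ nodes.
\end{proof}

\subsection{Lower Bounds}\label{sec:limits}

For completeness, we record why Theorem~\ref{thm:main} is tight. When $t=0$ every pair must communicate, so the number of rounds is at least the diameter, which is $\Omega(\log n)$ in bounded degree. Next, a network of maximum degree $d\ge1$ has an independent set of size $\lfloor t/d\rfloor$ for every $t\le n/2$. Corrupting its at most $t$ neighbors dooms all but at most one of its members. So in fixed degree the loss must be linear in $t$. Finally, an averaged form of Dolev's cut argument~\cite{Dol82} shows that $\delta$ cannot be made small once $t$ reaches $n/2-1$.

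\begin{theorem}
Let $n$ be even. For every scheme on an $n$-node network of maximum degree less than $(n-1)/5$, some set of $n/2-1$ faulty nodes dooms more than $n/10$ honest nodes.
\end{theorem}
\begin{proof}
Suppose not, and for each fault set $Y$ of this size fix a doomed set $D(Y)$ of size at most $n/10$. Choose distinct $u,v$ uniformly, and split the other nodes uniformly into equal parts $Y_0$ and $Y_1$. Given $Y_i$, each of $u$ and $v$ is uniform in $V\setminus Y_i$, so it lies in $D(Y_i)$ with probability less than $1/5$. Also, $u$ and $v$ are adjacent with probability less than $1/5$. Hence for some outcome they are nonadjacent and outside $D(Y_0)\cup D(Y_1)$.

We define two executions together, round by round. In execution $i\in\{0,1\}$, the bit of $u$ is $i$ and the faulty set is $Y_i$. Each faulty node sends to $v$ what it sends to $v$ in the other execution, where it is honest, and sends nothing else. Then $v$ receives the same messages in both executions, so its output is wrong in one of them. This is a contradiction.
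\end{proof}

\section{Conclusion and Future Work}

We have shown that bounded-degree networks can match the fault tolerance of Upfal's exponential-work protocols using $O(\log n)$ rounds and $(\log n)^{2+o(1)}$ work, for any constant fraction of faults below one half. With one more logarithmic factor, they can do so against mobile faults.

Several questions remain. Our protocols are deterministic, but we find them by sampling, and we do not know how to check a sample efficiently. Is there an explicit scheme with polylogarithmic work and $O(t)$ doomed nodes? We have also not shown that our work bounds are optimal. The factor $(\log n)^{o(1)}$ comes from the depth of the recursion, and the extra logarithm for mobile faults comes only from the union bound, so both may be avoidable. Finally, we rely on having two commuting families of expanding permutations. Can the same guarantees be achieved with polylogarithmic work on every sufficiently good expander?

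\end{document}
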